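\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{examples}[subsection]{Examples}
\newtheorem{notn}[subsection]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\Zp}{\mathbb Z/p}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Hc}{H^1_{\mathrm{cyc}}}

\begin{document}
\title{The Massey vanishing conjecture for global fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We prove that the Massey vanishing conjecture holds for function fields of curves over finite fields, for products of every length and for every prime $p$. We also prove it for the Galois group of the maximal extension of any global field unramified outside $S$, when $S$ contains the places above $p$ and $\infty$ and has density one, or is merely Frobenius dense. The main tool is Poitou--Tate duality, so we get a short new proof of the theorem of Harpaz--Wittenberg on number fields as well.
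\end{abstract}
\maketitle

\section{Introduction}

\begin{defn}\label{massey} Let $p$ be a prime number, let $G$ be a profinite group, and write $H^i(G)$ for the continuous cohomology group $H^i(G,\Zp)$. Fix $n\geq3$ and $a_1,\ldots,a_n\in H^1(G)=\mathrm{Hom}(G,\Zp)$. A {\it defining system} for these classes is a family of continuous maps $c_{ij}:G\to\Zp$, where $0\leq i<j\leq n$ and $(i,j)\neq(0,n)$, such that
$$c_{i-1,i}=a_i\quad\textrm{and}\quad\delta(c_{ij})=\sum_{i<k<j}c_{ik}\cup c_{kj}.$$
Its {\it value} is the class of the $2$-cocycle $\sum_{0<k<n}c_{0k}\cup c_{kn}$. The {\it Massey product} $\langle a_1,\ldots,a_n\rangle\subseteq H^2(G)$ is the set of all such values. It is {\it defined} when it is non-empty, and it {\it vanishes} when it contains zero.
\end{defn}
\begin{defn} The group $G$ has the {\it Massey vanishing property with respect to $p$} if, for all $n\geq3$, every defined product $\langle a_1,\ldots,a_n\rangle$ vanishes. The {\it Massey vanishing conjecture with respect to $p$} holds for a field $K$ if its absolute Galois group $G(K)$ has this property.
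\end{defn}
Min\'a\v c and T\^an conjectured that this is so for all fields (see \cite{MT1} and \cite{MT2}). Over an arbitrary field the assertion is true for $n=3$ (see \cite{Ma}, \cite{EM} and \cite{MT2}), and for $n=4$, $p=2$ (see \cite{MS}). For all $n$ it is known for local fields \cite{MT1}, for number fields \cite{HW2}, for fields of virtual cohomological dimension at most $1$ and pseudo $p$-adically closed fields \cite{PS}, and for fields which contain a primitive $p$-th root of unity and have finitely many $p$-th power classes (see \cite{Ps} and the work of Quadrelli quoted there). On the other hand Min\'a\v c, T\^an and Tho \cite{MTT} have just found counterexamples for $n=4$ and every odd $p$, over function fields of dimension $2p$. They ask for which $n$, $p$ and $K$ vanishing does hold. Our first main result answers this for the remaining half of the global fields.
\begin{thm}\label{main} Let $K$ be the function field of a curve over a finite field. Then the Massey vanishing conjecture holds for $K$ with respect to every prime number.
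\end{thm}
\begin{rem} The essential case is when $K$ contains a primitive $p$-th root of unity, which is automatic for $p=2$ in odd characteristic. To our knowledge only the cases $n=3$ and $(n,p)=(4,2)$ were known for such $K$. If $p\neq\mathrm{char}(K)$ and there is no such root, one can also use the local-global principle of \cite{JR}. The proof of Harpaz and Wittenberg in \cite{HW2} rests on their theorem \cite{HW1} about rational points on homogeneous spaces, which they establish over number fields. Note that it is not enough to assume $a_i\cup a_{i+1}=0$ for all $i$ in place of definedness. See Example A.15 of \cite{GMT} for a counterexample over $\mathbb Q$, and \cite{PQ} for one over $\mathbb F_l(t)$.
\end{rem}
Our method works in every characteristic, and it allows us to restrict the ramification.
\begin{defn} Let $K$ be a global field and let $S$ be a set of places of $K$. We write $G_S$ for the Galois group of the maximal separable extension of $K$ unramified outside $S$. We call $S$ {\it Frobenius dense} if for every finite Galois extension $L/K$, every $\sigma\in\mathrm{Gal}(L/K)$ is a Frobenius element at infinitely many places in $S$ which are unramified in $L$.
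\end{defn}
\begin{examples} By Chebotarev's theorem every set of Dirichlet density one is Frobenius dense. This includes the set of all places, for which $G_S=G(K)$. There are also Frobenius dense sets of density zero: list the countably many pairs $(L,\sigma)$, each infinitely often, and choose for them places of rapidly growing norm.
\end{examples}
\begin{thm}\label{restricted} Let $K$ be a global field of characteristic different from $p$. Let $S$ be a Frobenius dense set which contains the archimedean places and the places above $p$, if there are any. Then $G_S$ has the Massey vanishing property with respect to $p$.
\end{thm}
When $K$ is a number field and $S$ is the set of all places this is the main theorem of \cite{HW2}. For smaller $S$ it appears to be new for number fields, too. With little or no ramification allowed the situation is different, since Massey products are then non-trivial arithmetic invariants (see \cite{Mo} and \cite{BCG}).

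We attach to every defining system an embedding problem with abelian kernel which is locally solvable everywhere. Its obstruction lies in a Tate--Shafarevich group which depends on the defining system. The key idea is to twist the defining system until its image is as large as possible. This kills the Tate--Shafarevich group, apart from at most one class, which we treat by hand.

The reduction to a local-global principle for an embedding problem is due to \cite{MT3} for $n=3$, and to \cite{HW2} in general. The local argument, where a character is used to cancel an obstruction class, comes from Theorem 4.3 of \cite{MT1} and section 3 of \cite{PS}. Enlarging the image by a twist is a form of Ikeda's theorem \cite{Ik}.

\section{Embedding problems and Massey products}

\begin{notn} Let $U$ be the group of upper triangular unipotent matrices over $\Zp$ whose rows and columns are indexed by $0,1,\ldots,n$. We write $g_{ij}$ for the entries of a matrix $g$, we write $I$ for the identity, and $E_{ij}$ for the matrix whose only non-zero entry is a $1$ in position $(i,j)$. Let
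$$\phi:U\longrightarrow(\Zp)^n,\qquad g\mapsto(g_{01},g_{12},\ldots,g_{n-1,n}),$$
and let $U'$ be the kernel of $\phi$. Let $Z$ be the central subgroup generated by $I+E_{0n}$ and set $\overline U=U/Z$. The map $\phi$, and all entries other than $g_{0n}$, are well-defined on $\overline U$. Homomorphisms and cochains of profinite groups are always continuous. Two non-zero characters are {\it proportional} if one is a scalar multiple of the other.
\end{notn}
\begin{defn} Let $\alpha=(a_1,\ldots,a_n):G\to(\Zp)^n$ be a homomorphism. A {\it lift} of $\alpha$ is a solution of the embedding problem on the left, and a {\it partial lift} is a solution of the one on the right:
$$\xymatrix{ & G\ar[d]^{\alpha}\ar@{.>}[ld]\\ U\ar[r]^{\phi\quad} & (\Zp)^n,}\qquad\qquad
\xymatrix{ & G\ar[d]^{\alpha}\ar@{.>}[ld]_{r}\\ \overline U\ar[r]^{\phi\quad} & (\Zp)^n.}$$
For a partial lift $r$ set $r_{ij}(g)=r(g)_{ij}$, so $r_{i-1,i}=a_i$. If $0\leq i\leq j\leq n$ and $(i,j)\neq(0,n)$, the diagonal block of $r$ with indices $i,\ldots,j$ is a representation of $G$. We denote it by $V_r[i,j]$, or simply by $V[i,j]$. It has a basis $e_i,\ldots,e_j$ with
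$$ge_l=\sum_{k=i}^lr_{kl}(g)e_k.$$
For $i\leq k<j$ it has the submodule $V[i,k]$, with quotient $V[k+1,j]$.
\end{defn}
\begin{thm}[Dwyer]\label{dwyer} The product $\langle a_1,\ldots,a_n\rangle$ is defined if and only if $\alpha$ has a partial lift. It vanishes if and only if $\alpha$ has a lift.
\end{thm}
\begin{proof} This is Theorem 2.4 of \cite{Dw}, except that $-\alpha$ appears there in place of $\alpha$. The sign is irrelevant by part $(a)$ of the next lemma.
\end{proof}
\begin{lemma}\label{reductions} The following hold:
\begin{enumerate}
\item[$(a)$] the existence of a lift, or of a partial lift, is not affected by multiplying each $a_i$ by a non-zero scalar, nor by reversing the order of the $a_i$,
\item[$(b)$] if $\alpha$ has a partial lift and $a_i=0$ for some $i$, then $\alpha$ has a lift.
\end{enumerate}
\end{lemma}
\begin{proof} Conjugation by a diagonal matrix rescales the coordinates of $\phi$ by arbitrary non-zero scalars. If $J$ is the permutation matrix of $i\mapsto n-i$, then the automorphism $g\mapsto J(g^{-1})^{\mathrm T}J$ of $U$ reverses these coordinates and changes their signs. These automorphisms preserve $Z$, so $(a)$ holds. In part $(b)$ the representation $V[0,i-1]\oplus V[i,n]$ is a lift.
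\end{proof}
\begin{defn} Let $r:G\to E$ be a homomorphism to a finite group, and let $A$ be an abelian normal subgroup of $E$. Conjugation via $r$ makes $A$ a $G$-module. For every $1$-cocycle $c:G\to A$ the map $cr:g\mapsto c(g)r(g)$ is a homomorphism congruent to $r$ modulo $A$. We call it the {\it twist of $r$ by $c$}. If $E=\overline U$ and $A\subseteq U'/Z$, then the twists of a partial lift of $\alpha$ are partial lifts of $\alpha$.
\end{defn}
\begin{notn}\label{hook} Let $N$ be the set of matrices $I+X$, where $X$ is in the span of
$$E_{02},E_{03},\ldots,E_{0n}\quad\textrm{and}\quad E_{1n}.$$
The product of any two of these matrices is zero, so $N$ is a group, which we identify with the additive group of this span. For $g\in U$ we have
\begin{equation}\label{conj}
g^{-1}E_{0j}g=\sum_{l\geq j}g_{jl}E_{0l},\qquad g^{-1}E_{1n}g=E_{1n}-g_{01}E_{0n}.
\end{equation}
Therefore $N$ is normal in $U$. Moreover $Z\subseteq N\subseteq U'$, since $n\geq3$. Two elements of $U$ are congruent modulo $N$ exactly when they agree outside the positions $(0,2),\ldots,(0,n)$ and $(1,n)$. Set $M=N/Z$. Every partial lift makes $N$ and $M$ into $G$-modules, because $Z$ is central.
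\end{notn}
\begin{defn}\label{obstruction} Let $r$ be a partial lift of $\alpha$, and let $s:G\to U$ be a continuous map which reduces to $r$. Then
$$z(g,h)=s(g)s(h)s(gh)^{-1}$$
is a $2$-cocycle with values in $Z$. Let $o(r)\in H^2(G,N)$ be the class of $z$, considered as a cocycle with values in $N$. The image of $o(r)$ in $H^2(G,M)$ is zero. Multiplying $s$ by a cochain $c:G\to N$ adds the coboundary of $c$ to $z$. Hence $o(r)=0$ if and only if there is a homomorphism $G\to U$ congruent to $s$ modulo $N$. Such a homomorphism is a lift of $\alpha$. The class $o(r)$ is compatible with pull-back along homomorphisms into $G$.
\end{defn}
\begin{lemma}\label{local} Assume that either $a_1=0$, or $a_1\cup H^1(G)=H^2(G)$. Then $o(r)=0$.
\end{lemma}
\begin{proof} If $a_1=0$, then the homomorphism $G\to U$ given by $V[0,0]\oplus V[1,n]$ agrees with $s$ outside the positions $(0,2),\ldots,(0,n)$, so $o(r)=0$. In the second case let $P\subseteq N$ be the submodule spanned by $E_{0n}$ and $E_{1n}$. By (\ref{conj}) the connecting map $H^1(G,P/Z)\to H^2(G,Z)$ is the cup product with $a_1$, up to sign, so it is surjective. Hence $H^2(G,Z)\to H^2(G,P)$ is zero, and so is $H^2(G,Z)\to H^2(G,N)$.
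\end{proof}
\begin{notn}\label{dual} For a $\Zp$-linear representation $V$ let $V^*=\mathrm{Hom}(V,\Zp)$. Let $e_2,\ldots,e_n,f$ be the basis of $N^*$ dual to $E_{02},\ldots,E_{0n},E_{1n}$. By (\ref{conj}) the action of $G$ on $N^*$ is given by $gf=f$ and
\begin{equation}\label{dualaction}
ge_l=\sum_{k=2}^lr_{kl}(g)e_k\quad(l<n),\qquad ge_n=\sum_{k=2}^nr_{kn}(g)e_k-a_1(g)f.
\end{equation}
Therefore $N^*/\langle f\rangle=V[2,n]$, while the submodule $M^*\subseteq N^*$ is $V[2,n-1]\oplus\langle f\rangle$.
\end{notn}

\section{Cocycles of unipotent groups}

\begin{defn} Let $V$ be a finite $G$-module. We write $\Hc(G,V)\subseteq H^1(G,V)$ for the group of classes of those cocycles $t$ which satisfy
$$t(g)\in(g-1)V\quad(\forall g\in G).$$
Coboundaries satisfy this condition. Such a cocycle vanishes on the kernel of the action of $G$, so it factors through the image of $G$ in $\mathrm{Aut}(V)$.
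\end{defn}
\begin{lemma}\label{scalar} Assume that $pV=0$, and that some element of $G$ acts on $V$ as a scalar $\lambda\neq1$. Then $\Hc(G,V)=0$.
\end{lemma}
\begin{proof} This is Sah's well-known argument. We may replace $G$ by its image in $\mathrm{Aut}(V)$, where the scalar is a central element $z$. For every cocycle $t$ the equation $t(zg)=t(gz)$ gives $(\lambda-1)t(g)=(g-1)t(z)$, so $t$ is a coboundary.
\end{proof}
\begin{lemma}\label{injective} Let $r$ be a partial lift of $\alpha$ and assume that $a_n\neq0$. Then the map $\Hc(G,N^*)\to\Hc(G,V[2,n])$ is injective.
\end{lemma}
\begin{proof} A class in the kernel is represented by a cocycle $\psi f$, where $\psi:G\to\Zp$ is a homomorphism. Given $g\in G$ write $\psi(g)f=(g-1)u$, and let $u_n$ be the coefficient of $e_n$ in $u$. Comparing the coefficients of $f$ and of $e_{n-1}$ using (\ref{dualaction}) we get
$$\psi(g)=-a_1(g)u_n\quad\textrm{and}\quad0=a_n(g)u_n.$$
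So $\psi$ vanishes outside the kernel of $a_n$. The complement of a proper subgroup generates $G$, hence $\psi=0$.
\end{proof}
\begin{defn} A partial lift is {\it full} if its image contains $U'/Z$. We say that $\alpha$ is {\it exceptional} if $p$ is odd, $n\geq4$, and $a_3,a_4$ are non-zero and proportional. In this case for every partial lift $r$ we set
$$\theta_r=r_{24}-\tfrac12a_3a_4,$$
where $a_3a_4$ is the pointwise product. Since $r_{24}(gh)=r_{24}(g)+r_{24}(h)+a_3(g)a_4(h)$, the map $\theta_r:G\to\Zp$ is a homomorphism. So $\theta_re_2$ is a cocycle with values in $V[2,j]$ for every $j\geq2$.
\end{defn}
\begin{prop}\label{key} Assume that all $a_i$ are non-zero, and let $r$ be a full partial lift of $\alpha$. If $\alpha$ is not exceptional, then $\Hc(G,V[2,n])=0$. If $\alpha$ is exceptional, then every element of $\Hc(G,V[2,n])$ is a multiple of the class of $\theta_re_2$.
\end{prop}
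\begin{proof} Let $V=V[2,n]$, and let $\Gamma$ be the image of $G$ in $\mathrm{Aut}(V)$, considered as a group of matrices indexed by $2,\ldots,n$. For $2\leq j<n$ the map $b_j(g)=g_{j,j+1}$ is a non-zero character of $\Gamma$, which corresponds to $a_{j+1}$. As $r$ is full, $\Gamma$ contains the group $\Gamma_0$ of all upper triangular unipotent matrices on which every $b_j$ vanishes. In particular for every $g\in\Gamma$ the matrix
$$\widehat g=I+\sum_jb_j(g)E_{j,j+1}$$
lies in $\Gamma$, and $g\in\Gamma_0\widehat g$.

Take a non-zero class in $\Hc(\Gamma,V)$. Represent it by a cocycle $t$ with values in $V[2,j]$, where $j$ is as small as possible, and let $t_k$ be the coefficient of $e_k$ in $t$. Then $t_j$ is a non-zero homomorphism $\Gamma\to\Zp$. The coefficient of $e_j$ in $(g-1)u$ is $\sum_{l>j}g_{jl}u_l$, so $t_j$ vanishes on
$$H=\{g\in\Gamma\mid g_{jl}=0\textrm{ for all }l>j\}.$$
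In particular $j<n$. The coboundary of $e_{j+1}$ has values in $V[2,j]$, and its coefficient of $e_j$ is $b_j$. So we are free to add a multiple of $b_j$ to $t_j$, and by minimality $t_j$ is not a multiple of $b_j$. If $b_j(g)=0$ then $\widehat g\in H$. Hence
\begin{equation}\label{kernel}
\mathrm{Ker}(b_j)=\Gamma_0H,
\end{equation}
and therefore $t_j$ does not vanish on $\Gamma_0$.
\begin{lemma}\label{far} We have $t_j(I+E_{jl})=0$ for every $l\geq j+3$.
\end{lemma}
\begin{proof} Choose $g\in\Gamma$ with $g=\widehat g$ and $b=b_j(g)\neq0$. The matrix $x=I+E_{j+1,l}$ lies in $\Gamma_0\cap H$. Consider the $e_k$ as column vectors, and let $w$ be the $l$-th row of $g^{-1}$. Its first non-zero entry is $w_l=1$. We have
$$gxg^{-1}=I+(e_{j+1}+be_j)w=(I+e_{j+1}w)\prod_{k\geq l}(I+E_{jk})^{bw_k}.$$
The first factor on the right lies in $\Gamma_0\cap H$, and $t_j(gxg^{-1})=t_j(x)=0$. Hence $\sum_{k\geq l}w_kt_j(I+E_{jk})=0$. The claim follows by descending induction on $l$.
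\end{proof}
The group $\Gamma_0$ is generated by the matrices $I+E_{il}$ with $l\geq i+2$, and those with $i\neq j$ lie in $H$. So by Lemma \ref{far} we must have $j\leq n-2$, and after multiplying $t$ by a non-zero scalar we get
\begin{equation}\label{entry}
t_j(h)=h_{j,j+2}\quad(\forall h\in\Gamma_0).
\end{equation}
For $g,h\in\Gamma$ the commutator $ghg^{-1}h^{-1}$ lies in $\Gamma_0$, and its $(j,j+2)$-entry is $b_j(g)b_{j+1}(h)-b_j(h)b_{j+1}(g)$. Since $t_j$ kills commutators, $b_j$ and $b_{j+1}$ are proportional. Suppose that $p=2$, and take $g$ with $b_j(g)=b_{j+1}(g)=1$. Then $g^2\in\Gamma_0$ has $(j,j+2)$-entry $1$, while $t_j(g^2)=0$. This contradicts (\ref{entry}), so $p$ is odd.

Now $\vartheta(g)=g_{j,j+2}-\frac12b_j(g)b_{j+1}(g)$ is a character of $\Gamma$. It agrees with $t_j$ on $\Gamma_0$ and on $H$. By (\ref{kernel}) their difference is a multiple of $b_j$, so we may assume that $t_j=\vartheta$. It only remains to show that $j=2$, since then $\alpha$ is exceptional and $t=\theta_re_2$.

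Suppose that $j\geq3$. The cocycle condition gives
$$t_{j-1}(gh)=t_{j-1}(g)+t_{j-1}(h)+b_{j-1}(g)t_j(h),$$
so $b_{j-1}(g)t_j(h)=b_{j-1}(h)t_j(g)$ whenever $g$ and $h$ commute. No group is the union of two proper subgroups, hence there is a $g\in\Gamma$ with $b_{j-1}(g)\neq0$ and $b_j(g)\neq0$. The matrix $h=I+(g-I)^2$ lies in $\Gamma_0$ and commutes with $g$. We have $b_{j-1}(h)=0$, but $t_j(h)=b_j(g)b_{j+1}(g)\neq0$ by (\ref{entry}). This is a contradiction.
\end{proof}

\section{Global duality and twists}

\begin{notn} In this section $K$, $p$ and $S$ are as in Theorem \ref{restricted}, and $G=G_S$. All modules are finite $G$-modules killed by $p$. The group $\mu_p$ of $p$-th roots of unity is such a module, and we set $V^\vee=\mathrm{Hom}(V,\mu_p)$. For $v\in S$ let $K_v$ be the completion of $K$ at $v$, and fix a decomposition map $G(K_v)\to G$. We write $x|_v$ for the pull-back of a class or cochain $x$ along this map. Let
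$$\Sha^i(V)=\mathrm{Ker}\Big(H^i(G,V)\longrightarrow\prod_{v\in S}H^i(K_v,V)\Big).$$
\end{notn}
\begin{thm}[Poitou--Tate]\label{duality} For every module $V$ the following hold:
\begin{enumerate}
\item[$(a)$] for $v\in S$ the cup product $H^1(K_v,V)\times H^1(K_v,V^\vee)\to H^2(K_v,\mu_p)\subset\mathbb Q/\mathbb Z$ is a perfect pairing of finite groups,
\item[$(b)$] there is a perfect pairing of finite groups $\Sha^2(V)\times\Sha^1(V^\vee)\to\mathbb Q/\mathbb Z$ which is functorial in $V$,
\item[$(c)$] an element of $\bigoplus_{v\in S}H^1(K_v,V^\vee)$ is the localisation of a class in $H^1(G,V^\vee)$ if and only if it is orthogonal to $H^1(G,V)$ under the sum of the pairings in $(a)$.
\end{enumerate}
\end{thm}
\begin{proof} See (7.2.6), (7.2.17), (8.6.7) and (8.6.10) of \cite{NSW}.
\end{proof}
\begin{lemma}\label{chebotarev} If $t\in H^1(G,V)$ satisfies $t|_v=0$ for all but finitely many $v\in S$, then $t\in\Hc(G,V)$. In particular $\Sha^1(V)\subseteq\Hc(G,V)$.
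\end{lemma}
\begin{proof} Represent $t$ by a cocycle. This cocycle and the action on $V$ factor through a finite quotient $\mathrm{Gal}(L/K)$. Since $S$ is Frobenius dense, every $\sigma\in\mathrm{Gal}(L/K)$ lies in a decomposition group of a place $v\in S$ with $t|_v=0$. The cocycle is a coboundary on this group, so its value at $\sigma$ lies in $(\sigma-1)V$.
\end{proof}
\begin{lemma}\label{grunwald} Let $T\subset S$ be a finite set such that $G(K_v)$ acts on $V^\vee$ through a cyclic group for every $v\in T$. Then $H^1(G,V)\to\bigoplus_{v\in T}H^1(K_v,V)$ is surjective.
\end{lemma}
\begin{proof} Let $(t_v)_{v\in T}$, where $t_v\in H^1(K_v,V^\vee)$, be orthogonal to the image. By part $(a)$ of Theorem \ref{duality} it is enough to show that every $t_v$ is zero. By part $(c)$ there is a $t\in H^1(G,V^\vee)$ with $t|_v=t_v$ for $v\in T$, and $t|_v=0$ for all other $v\in S$. By Lemma \ref{chebotarev} we have $t\in\Hc(G,V^\vee)$. So $t$ comes from the image of $G$ in $\mathrm{Aut}(V^\vee)$, and it is trivial on each cyclic subgroup of this image. Hence $t_v=0$ for $v\in T$.
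\end{proof}
\begin{prop}\label{twist} Let $r:G\to E$ be a homomorphism to a finite group, and let $A$ be an abelian normal subgroup of $E$ killed by $p$. Let $T\subset S$ be a finite set such that $G(K_v)$ acts on $A^\vee$ through a cyclic group for $v\in T$, and choose classes $c_v\in H^1(K_v,A)$ for $v\in T$. Then there is a cocycle $c:G\to A$ such that $c|_v$ represents $c_v$ for every $v\in T$, and
$$\mathrm{Im}(cr)=A\cdot\mathrm{Im}(r).$$
\end{prop}
\begin{proof} Since $S$ is Frobenius dense, we can choose pairwise different non-archimedean places $w(x)\in S\setminus T$, one for each $x\in A$, such that $r|_{w(x)}$ is trivial and $\mu_p\subset K_{w(x)}$. Let $c_{w(x)}:G(K_{w(x)})\to A$ be the unramified homomorphism which sends the Frobenius element to $x$. By Lemma \ref{grunwald} there is a cocycle $c$ with the chosen classes at all places in $T$ and at all $w(x)$. At $w(x)$ there are no non-zero coboundaries, so $(cr)|_{w(x)}=c_{w(x)}$. Therefore $A\subseteq\mathrm{Im}(cr)$. As $cr$ and $r$ are congruent modulo $A$, the claim follows.
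\end{proof}
\begin{cor}\label{full} If $\alpha:G\to(\Zp)^n$ has a partial lift, then it has a full partial lift.
\end{cor}
\begin{proof} For $1\leq k\leq n$ let $R_k$ be the set of matrices $I+X$, where $X$ is in the span of those $E_{ij}$ with $i<k\leq j$ and $j-i\geq2$. Any two of these $E_{ij}$ have product zero. Moreover every $U$-conjugate of $E_{ij}$ is a linear combination of the $E_{i'j'}$ with $i'\leq i$ and $j'\geq j$. Hence $R_k$ is an abelian normal subgroup of $U$ killed by $p$, and $Z\subseteq R_k\subseteq U'$. Together the $R_k$ generate $U'$. Now apply Proposition \ref{twist}, with $T$ empty, to $A=R_1/Z,\ldots,R_n/Z$ in turn.
\end{proof}
\begin{prop}\label{criterion} Let $r$ be a partial lift of $\alpha:G\to(\Zp)^n$ such that the map $\Sha^1(M^\vee)\to\Sha^1(N^\vee)$ is surjective. Then $\alpha$ has a lift.
\end{prop}
\begin{proof} Let $v\in S$ be a place with $a_1|_v\neq0$. By local duality $H^2(K_v,\Zp)$ is zero unless $\mu_p\subset K_v$. In the latter case it has order at most $p$, and the cup product on $H^1(K_v,\Zp)$ is non-degenerate. Either way $a_1|_v\cup H^1(K_v,\Zp)=H^2(K_v,\Zp)$. So Lemma \ref{local} applies to $G(K_v)$ for every $v\in S$, whether $a_1|_v$ is zero or not. We get that $o(r)\in\Sha^2(N)$.

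The image of $o(r)$ in $\Sha^2(M)$ is zero. By the functoriality in part $(b)$ of Theorem \ref{duality} the class $o(r)$ is orthogonal to the image of $\Sha^1(M^\vee)$, that is, to all of $\Sha^1(N^\vee)$. Hence $o(r)=0$, and $\alpha$ has a lift.
\end{proof}
\begin{cor}\label{good} Assume that $\mu_p\subset K$ and $a_n\neq0$. Let $r$ be a partial lift of $\alpha$ such that the map $\Sha^1(V[2,n-1])\to\Sha^1(V[2,n])$ is surjective. Then $\alpha$ has a lift. In particular this holds if $\Sha^1(V[2,n])=0$.
\end{cor}
\begin{proof} We may identify $V^\vee$ with $V^*$ for every module $V$. By Notation \ref{dual} the map in the claim factors as
$$\Sha^1(V[2,n-1])\longrightarrow\Sha^1(M^*)\longrightarrow\Sha^1(N^*)\longrightarrow\Sha^1(V[2,n]).$$
The last arrow is injective by Lemmas \ref{injective} and \ref{chebotarev}. So the middle arrow is surjective, and Proposition \ref{criterion} applies.
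\end{proof}

\section{Massey products over global fields}

We keep the notation of the previous section. The following lemma is Theorem 8.1 of \cite{MT4} when $S$ is the set of all places. We give a proof since we need to control the ramification.
\begin{lemma}\label{constant} Assume that $p$ is odd and $\mu_p\subset K$. Then $(a,a,\ldots,a):G\to(\Zp)^n$ has a lift for every $a\in H^1(G)$.
\end{lemma}
\begin{proof} The character $a$ is the Kummer character of some $b\in K^*$ whose valuations outside $S$ are divisible by $p$. The class group of the ring of $S$-integers is the Galois group of a finite abelian extension of $K$ in which every place in $S$ splits completely. It is trivial, as $S$ is Frobenius dense. So we may assume that $b$ is an $S$-unit.

Choose $k$ with $p^k>n$. Let $\zeta$ be a primitive $p^k$-th root of unity, and let $\beta$ be a $p^k$-th root of $b$. Then $K(\zeta,\beta)/K$ is unramified outside $S$. Define $u,m:G\to\mathbb Z/p^k$ by $g(\zeta)=\zeta^{u(g)}$ and $g(\beta)=\zeta^{m(g)}\beta$. We have $u(g)\equiv1\bmod p$, and $m\bmod p$ is $a$, up to a non-zero scalar. Since $m(gh)=m(g)+u(g)m(h)$, the rule
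$$(gF)(x)=x^{m(g)}F(x^{u(g)})$$
defines a linear action of $G$ on $R=(\Zp)[x]/(x^{p^k}-1)$. Set $y=x-1$, so that $R=(\Zp)[y]/(y^{p^k})$. As $p\geq3$ and $u(g)\equiv1\bmod p$, we have $x^{u(g)}-1\equiv y\bmod y^3$. Therefore
$$g(y^i)\equiv y^i+m(g)y^{i+1}\mod y^{i+2}.$$
So the action on $R/(y^{n+1})$, written in the basis $y^n,\ldots,y,1$, is a lift of the reduction of $(m,\ldots,m)$. The claim follows from part $(a)$ of Lemma \ref{reductions}.
\end{proof}
\begin{proof}[Proof of Theorem \ref{restricted}] Let $\alpha=(a_1,\ldots,a_n)$ have a partial lift $r$. By Theorem \ref{dwyer} we must show that it has a lift. By part $(b)$ of Lemma \ref{reductions} we may assume that every $a_i$ is non-zero.

First suppose that $\mu_p\not\subset K$. Some $g\in G$ acts on $\mu_p$ by a scalar $\lambda\neq1$. As $|U|$ is a power of $p$, the element $g^{|U|}$ acts trivially on $N$, and by $\lambda$ on $\mu_p$. So it acts on $N^\vee$ by $\lambda$. Hence $\Sha^1(N^\vee)=0$ by Lemmas \ref{scalar} and \ref{chebotarev}, and we are done by Proposition \ref{criterion}.

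From now on $\mu_p\subset K$. By Corollary \ref{full} we may assume that $r$ is full. If $\alpha$ is not exceptional, then $\Sha^1(V[2,n])=0$ by Proposition \ref{key} and Lemma \ref{chebotarev}, so $\alpha$ has a lift by Corollary \ref{good}. This settles the case $p=2$, and the case $n=3$.

Assume therefore that $\alpha$ is exceptional. By Proposition \ref{key} and Lemma \ref{chebotarev}, for every full partial lift $r'$ the group $\Sha^1(V_{r'}[2,n])$ lies in the span of the class of $\theta_{r'}e_2$. So it is zero as soon as this class is non-zero at a single place in $S$. By Corollary \ref{good} we get:
\begin{enumerate}
\item[$(*)$] if there are a full partial lift $r'$ and a place $v\in S$ such that $\theta_{r'}e_2$ has non-zero class in $H^1(K_v,V_{r'}[2,n])$, then $\alpha$ has a lift.
\end{enumerate}
We will find $r'$ by changing two entries in the last column of $r$.
\begin{lemma}\label{column} For every $v\in S$ and $c_v\in H^1(K_v,V_r[1,2])$ there are a cocycle $c=c_1e_1+c_2e_2:G\to V_r[1,2]$ whose class at $v$ is $c_v$, and a full partial lift $r'$ with
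$$r'_{1n}=r_{1n}+c_1,\qquad r'_{2n}=r_{2n}+c_2,$$
whose other entries are the same as those of $r$.
\end{lemma}
\begin{proof} The matrices $I+E_{0n}$, $I+E_{1n}$ and $I+E_{2n}$ generate an abelian normal subgroup of $U$, which lies in $U'$ since $n\geq4$. Let $A$ be its image in $\overline U$. The rule $I+E_{in}\mapsto e_i$, for $i=1,2$, identifies the $G$-module $A$ with $V_r[1,2]$. Twisting by a cocycle $c:G\to A$ adds $c$ to the last column, and changes nothing else. The group $G$ acts on $A^\vee\cong A^*$ through $a_2$, so through a cyclic group. Now apply Proposition \ref{twist} with $T=\{v\}$ and set $r'=cr$.
\end{proof}
Let us first treat the case $n\geq5$. If the class of $\theta_re_2$ in $H^1(G,V_r[2,n-1])$ lies in $\Sha^1(V_r[2,n-1])$, then this group maps onto $\Sha^1(V_r[2,n])$, and Corollary \ref{good} applies. So we may assume that there is a $v\in S$ such that the class $\tau$ of $\theta_re_2$ in $H^1(K_v,V_r[2,n-1])$ is non-zero. By $(*)$ we may also assume that $\tau$ lies in the kernel of
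\begin{equation}\label{inclusion}
H^1(K_v,V_r[2,n-1])\longrightarrow H^1(K_v,V_r[2,n]).
\end{equation}
Consider the last column of $r$, that is, the cocycle
$$Y=\sum_{i=1}^{n-1}r_{in}e_i:G\longrightarrow V_r[1,n-1].$$
By the long exact sequence the kernel of (\ref{inclusion}) is spanned by the image of $Y|_v$ in $H^1(K_v,V_r[2,n-1])$. So this image is a multiple of $\tau$, and hence $Y|_v$ has class zero in $H^1(K_v,V_r[3,n-1])$. Therefore the class of $Y|_v$ in $H^1(K_v,V_r[1,n-1])$ is the image of some $d\in H^1(K_v,V_r[1,2])$.

Let $r'$ be given by Lemma \ref{column} for $c_v=-d$. Then $V_{r'}[1,n-1]=V_r[1,n-1]$, and $\theta_{r'}=\theta_r$ because $n\geq5$. The last column $Y+c$ of $r'$ is a coboundary at $v$, so the map (\ref{inclusion}) for $r'$ is injective. As $\tau\neq0$, the assumption of $(*)$ holds for $r'$ and $v$. So $\alpha$ has a lift.

Finally let $n=4$. If $a_1$ and $a_2$ are not proportional, then $(a_4,a_3,a_2,a_1)$ is not exceptional. It has a partial lift by part $(a)$ of Lemma \ref{reductions}, so it has a lift by what we have already proved, and hence so does $\alpha$. If all four characters are proportional, we are done by Lemmas \ref{reductions} and \ref{constant}. In the remaining case $a_2$ and $a_4$ are not proportional. Since $S$ is Frobenius dense, there is a non-archimedean $v\in S$ with
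$$a_2|_v=0\quad\textrm{and}\quad a_4|_v\neq0.$$
As $\mu_p\subset K_v$, the space $H^1(K_v,\Zp)\cong K_v^*/K_v^{*p}$ has dimension at least two. So it contains a character $\chi$ such that $\theta_r|_v+\chi$ is not a multiple of $a_4|_v$. Because $a_2|_v=0$, the group $G(K_v)$ acts trivially on $V_r[1,2]$. Let $r'$ be given by Lemma \ref{column} for $c_v=\chi e_2$. Then $\theta_{r'}=\theta_r+c_2$, so $\theta_{r'}|_v=\theta_r|_v+\chi$.

Suppose that $\theta_{r'}e_2$ is the coboundary of $u_2e_2+u_3e_3+u_4e_4\in V_{r'}[2,4]$ on $G(K_v)$. Comparing the coefficients of $e_3$ we get $u_4a_4|_v=0$, so $u_4=0$. Comparing the coefficients of $e_2$ we then get $\theta_{r'}|_v=u_3a_3|_v$. This is a multiple of $a_4|_v$, contrary to the choice of $\chi$. So the assumption of $(*)$ holds, and $\alpha$ has a lift.
\end{proof}
\begin{proof}[Proof of Theorem \ref{main}] If $p$ is the characteristic of $K$, then $H^2(K,\Zp)=0$ (see II.2.2 of \cite{Se}), so every defined Massey product vanishes. Otherwise apply Theorem \ref{restricted} to the set of all places of $K$.
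\end{proof}
\begin{cor} The Massey vanishing conjecture holds, with respect to every prime number, for every algebraic extension $L$ of a global field $K$.
\end{cor}
\begin{proof} We may assume that $L/K$ is separable. A partial lift $G(L)\to\overline U$ extends to a homomorphism on an open subgroup of $G(K)$ containing $G(L)$. This subgroup is the absolute Galois group of a global field, so the induced map to $(\Zp)^n$ has a lift by Theorems \ref{main} and \ref{restricted}. Now restrict this lift to $G(L)$.
\end{proof}

\end{document}
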